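\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{statement}{Statement}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\def\proof{\smallskip\noindent{\it Proof.} }
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\bE{{\mathbb E}}
\def\cG{{\cal G}}
\def\cc{{\mathfrak c}}
\def\rk{\operatorname{rk}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{$L^2$-spectral invariants and percolation on Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that on every Cayley graph the integrated
density of states of Bernoulli bond percolation has a nonzero continuous part
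whenever $p_c<p<1$. For $p<p_c$ it is a pure jump function, so the percolation
threshold of any finitely generated group is also a spectral threshold. No
assumption on the growth, amenability or soficity of the group is needed.

\tableofcontents

\section{Introduction}
The integrated density of states of an operator on a graph may have jumps.
They are the main difficulty in proving its uniform existence, which Elek
\cite{Elek} approached through weakly convergent graph sequences. In this paper
we ask when the jumps carry all the mass, and we answer this for bond
percolation on Cayley graphs.

\subsection{Percolation graphs and their integrated densities of states}
Let $\Gamma$ be an infinite finitely generated group with unit $o$, and let $G$
be its Cayley graph with respect to a finite symmetric generating set $S$,
$o\notin S$. Declare each edge open with probability $p$, independently. Let
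$\omega$ be the graph of open edges and $A$ its adjacency operator on
$\ell^2(\Gamma)$. The {\bf density of states} is the probability measure
$$\mu_p(\,\cdot\,)=\bE\,\<\chi_{(\cdot)}(A)\delta_o,\delta_o\>\,,$$
and its distribution function is the {\bf integrated density of states}. If a
sequence of finite graphs converges weakly to $G$, then $\mu_p$ is the limiting
eigenvalue distribution of their percolation subgraphs.

Let $p_c$ be the threshold for the existence of infinite clusters. If all
clusters are finite, then $\mu_p$ is purely atomic, since there are only
countably many finite graphs. Above $p_c$ atoms still come from the finite
clusters. They also come from finitely supported eigenfunctions of the infinite
clusters, and on $\bZ^d$ they are dense in the spectrum \cite{CCFST,Ves}.

\begin{question}\label{q1}
For which $G$ and $p$ is $\mu_p$ purely atomic?
\end{question}

\subsection{The periodic case}
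For $p=1$ we obtain the spectral measure of an element of the group algebra.
Infinite connected graphs can have purely atomic measures.

\begin{statement}\label{sGZ}{\rm \cite{GZ}}
The lamplighter group $(\bZ/2)\wr\bZ$ has a Cayley graph for which $\mu_1$ is
purely atomic.
\end{statement}

Lehner, Neuhauser and Woess \cite{LNW} explained this through percolation. They
identified the spectral measures of lamplighter walks over $\Gamma$, with $q$
states per lamp, with the densities of states of percolation on $G$ at $p=1/q$.
Lamps on the vertices correspond to site percolation and lamps on the edges to
bond percolation. They deduced that these walks have pure point spectrum when
the clusters are finite. The supercritical case was left open.

\subsection{The random case}
Bordenave, Sen and Vir\'ag answered Question \ref{q1} in two cases.

\begin{statement}\label{sBSV}{\rm \cite{BSV}}
Let $G$ be the square lattice or a regular tree of degree at least three. Then
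$\mu_p$ has a continuous part if and only if $p>p_c$.
\end{statement}

Their proofs rest on planarity in the first case and on the absence of cycles
in the second. They asked about higher dimensional lattices, about nonamenable
and hyperbolic graphs, and about the monotonicity of the atoms. The type of
$\mu_p$ should be distinguished from the spectral type of the random operator
itself. On regular trees, absolutely continuous spectrum of $A$ appears only
strictly after $p_c$ \cite{BO}.

\subsection{Our results}
We prove that the answer to Question \ref{q1} has the same form on all groups.

\vskip0.1in\noindent
{\bf Main result} {\it (Theorem \ref{main}) If $G$ is any Cayley graph and
$p_c<p<1$, then $\mu_p$ is not purely atomic.}
\vskip0.1in

By Statement \ref{sGZ} this fails for $p=1$. In general, therefore, the
continuous part cannot be inherited from $G$. It has to be produced by the
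disorder. As a consequence we obtain continuous spectrum for the lamplighter
walks with lamps on the edges in the whole supercritical range.

The proof follows the von Neumann dimension $h(I)$ of the part of the nonzero
point spectrum that can be seen from an invariant set of vertices $I$. If
$\mu_p$ is purely atomic, then $h(I)$ tends to zero with the density of $I$. In
Section \ref{combs} we find small dangling combs in the clusters, whose teeth
can be resampled freely. In Section \ref{eigen} we show that a set of roots of
combs can be replaced by a nearby set at a very small relative loss in $h$,
provided that it is not crowded. In a group of fast growth, a point cannot be
moved to a much sparser set in one such step. Our main device is to make many
short steps, along the lines of a stationary branching random walk read
backwards in time. Section \ref{walks} contains the random walk estimates.
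In Section \ref{final} we obtain arbitrarily sparse sets on which $h$ stays
bounded below.

The one deep input from percolation theory is the supercritical sharpness
theorem of Diskin, Easo, Radhakrishnan, Sudakov and Tassion
(Statement \ref{sharp}). The use of shortest paths to control multiplicities,
as in Lemma \ref{indep}, goes back to \cite{KS,BSV}. Lemma \ref{resample} is a
discrete substitute for spectral averaging. Norm bounds related to the one in
Lemma \ref{anti} were used for the Anderson--Bernoulli model in \cite{SVW}.

\section{Combs and sockets}\label{combs}
Until the end of the proof of Theorem \ref{main} we fix $G$ and $p_c<p<1$, and
we write $\mu=\mu_p$. Positive constants $c,C$ depend only on $G$ and $p$. The
degree of $G$ is $D$, its metric is $d_G$, and $V(r)$ is the number of vertices
in a ball of radius $r$. Since $p_c<1$, the group is not virtually cyclic.
Hence $D\geq3$ and $V(r)\geq cr^2$ (see \cite{Mann}). All functions are real
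valued.

\subsection{Combs}
\begin{definition}
A {\bf comb of order $s\geq1$} is a subtree of $G$ consisting of a path
$u_0,u_1,\dots,u_{6s}$, the {\bf spine}, and $2s$ further pendant edges, the
{\bf switches}. The switches are attached to $2s$ distinct vertices among
$u_1,\dots,u_{6s-1}$, which form $s$ pairs of consecutive vertices. Their other
endpoints are the {\bf teeth}. We call $u_0$ the {\bf root}. All the other
vertices form the {\bf body}.
\end{definition}

\begin{lemma}\label{geodesic}
Every geodesic $u_0,\dots,u_{6s}$ of $G$ is the spine of a comb with no switch
at $u_1$.
\end{lemma}
\proof
For $0<i<6s$ choose a neighbour $w_i$ of $u_i$ off the geodesic. If $w_i=w_j$,
then $|i-j|\leq2$. So each window $\{6k+2,\dots,6k+5\}$, $0\leq k<s$, contains
consecutive indices $i,i+1$ with $w_i\neq w_{i+1}$. Vertices chosen in
different windows are distinct. \qed

\vskip0.1in
Keep the spine of a comb, and keep each switch independently with probability
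$p$. Let $\xi_i=1$ if a switch at $u_i$ is present and $\xi_i=0$ otherwise. Fix
$\lambda\neq0$ and consider the functions $\phi$ on the comb which satisfy the
eigenvalue equation with eigenvalue $\lambda$ at every vertex of the body. The
value at a tooth next to $u_i$ is $\xi_i\phi(u_i)/\lambda$, and
$$\phi(u_{i-1})=(\lambda-\xi_i/\lambda)\phi(u_i)-\phi(u_{i+1})\qquad
(1\leq i\leq 6s),$$
where $\phi(u_{6s+1})=0$. Thus these functions form a line, and the ratio
$$v_\lambda=\phi(u_1)/\phi(u_0)\in\bR\cup\{\infty\}$$
is well defined.

\begin{lemma}\label{anti}
There is $\gamma=\gamma(D,p)<1$ such that $\bP(v_\lambda=t)\leq\gamma^s$ for
every comb of order $s$, every $t$, and every $\lambda$ with
$0<|\lambda|\leq D$.
\end{lemma}
\proof
Consider the bijections $M(g)=1/(\lambda-g)$ and $T(g)=g+1/\lambda$ of
$\bR\cup\{\infty\}$. The ratios $g_i=\phi(u_i)/\phi(u_{i-1})$ satisfy
$g_i=M(T^{\xi_i}g_{i+1})$ and $g_{6s+1}=0$. Let $U_M,U_T$ be the corresponding
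unitaries on $\ell^2(\bR\cup\{\infty\})$, taken with counting measure, and let
$Q=(1-p)\,\mathrm{Id}+pU_T$. The law of $v_\lambda=g_1$ is obtained from
$\delta_0$ by applying unitaries and $s$ copies of $QU_MQ$. It is therefore
enough to bound $\|QU_MQ\|$ away from $1$.

Let $W=[-D-1,D+1]$ and $k=D(2D+3)$. The nine intervals $T^{kl}W$,
$0\leq l\leq8$, are disjoint. Any $f$ has norm at most $\|f\|/3$ on one of
them, whence
\begin{equation}\label{nine}
\|f\chi_W\|\leq\|f\|/3+8k\|U_Tf-f\|\,.
\end{equation}
Now let $\|f\|=1$, $f'=U_MQf$ and $\epsilon=1-\|Qf'\|^2$. For every $g$ we have
$\|Qg\|^2=\|g\|^2-p(1-p)\|U_Tg-g\|^2$. So the norms $\|U_Tf-f\|$,
$\|U_Tf'-f'\|$ and $\|Qf-f\|$ are at most $C\sqrt\epsilon$. As $M$ maps the
complement of $W$ into $W$, we have $\|(Qf)\chi_{W^c}\|\leq\|f'\chi_W\|$.
Applying (\ref{nine}) to $f$ and $f'$ gives
$$1\leq\|f\chi_W\|+\|f\chi_{W^c}\|\leq 2/3+C\sqrt\epsilon\,.$$
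Hence $\epsilon\geq c$. \qed

\subsection{Sockets}
Choose $\kappa$ so that for each $s$ at most $\kappa^s$ combs of order $s$
contain a given vertex. Give the vertices independent {\bf labels}, also
independent of $\omega$. The label of $w$ equals any given comb of order $s$
containing $w$ with probability $(2\kappa)^{-s}$, and it is blank with the
remaining probability.

\begin{definition}
A comb $\cc$ is a {\bf socket} if
\begin{itemize}
\item all its vertices carry the label $\cc$,
\item the edges of its spine are open,
\item all other edges meeting its body are closed, except possibly its
switches.
\end{itemize}
The {\bf skeleton} $\omega^*$ is obtained from $\omega$ by closing the switches
of all sockets.
\end{definition}

A given comb of order $s$ is a socket with probability at least $e^{-Cs^2}$.
The combs satisfying the first condition are determined by the labels and are
pairwise vertex-disjoint. Whether such a comb is a socket does not depend on
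its own switches or on those of the other such combs. Consequently, {\it given
the labels and $\omega^*$, the switches of the sockets are independent and open
with probability $p$}.

Let $d$ be the graph distance in $\omega^*$. It agrees with the distance in
$\omega$ on the vertices that are not teeth of sockets. Let $K$ be the union of
the infinite clusters of $\omega^*$, and let $\theta=\bP(o\in K)$. Only pendant
edges were removed, so $\theta>0$. From now on a {\bf root} means the root of a
socket.

\begin{lemma}\label{abundant}
Let $B_\omega(R)$ be the ball of radius $R$ around $o$ in $\omega$. For all
$R,n,s\geq1$,
$$\bP\big(|B_\omega(R)|\geq n\mbox{ and }B_\omega(R)
\mbox{ contains no root of order }s\big)\leq e^{Cs^2}/n\,.$$
\end{lemma}
\proof
We may assume $n\geq2V(6s)$. Given a comb $\cc$ of order $s$, call a vertex
reachable if it is joined to $o$ by an open path of length at most $R$ avoiding
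the body of $\cc$. Let $F_\cc$ be the event that the root of $\cc$ is reachable
and that no socket of order $s$ at $d_G$-distance at least $2$ from $\cc$ has a
reachable root. This event is independent of the event that $\cc$ is a socket.

Suppose that $\cc,\cc'$ are sockets and that $F_\cc$ and $F_{\cc'}$ both hold.
A shortest open path to the root of $\cc'$ does not enter the body of $\cc$,
which is a dead end. So $d_G(\cc,\cc')\leq1$. Thus at most $V(13s)$ sockets
$\cc$ satisfy $F_\cc$, and therefore $\sum_\cc\bP(F_\cc)\leq e^{Cs^2}$.

On the event in the lemma there are at least $n/2$ vertices $y\in B_\omega(R)$
with $d_G(o,y)>6s$. Follow a shortest open path from $o$ to $y$ until it first
comes to $d_G$-distance $6s$ from $y$. From there continue to $y$ along a
geodesic of $G$. Lemma \ref{geodesic} turns this geodesic into a comb $\cc$
whose body lies at distance less than $6s$ from $y$. Then $F_\cc$ holds.
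Different $y$ give different combs, so Markov's inequality finishes the
proof. \qed

\section{Eigenspaces seen from invariant sets}\label{eigen}
\subsection{The von Neumann dimension}
We call a random object {\bf invariant} if it is a $\Gamma$-equivariant
measurable function of $\omega$, the labels, and further i.i.d.\ variables
attached to the vertices. An invariant closed subspace
$W\subseteq\ell^2(\Gamma)$ with orthogonal projection $\Pi$ has dimension
$\dim W=\bE\<\Pi\delta_o,\delta_o\>$. This is the von Neumann dimension over
the crossed product algebra (see \cite{Lueck} and \cite[Section 5]{AL}). It is
additive on orthogonal sums, and $\dim\ell^2(I)=\bP(o\in I)$ for an invariant
set $I$. If $L$ is a bounded invariant operator on an invariant closed subspace
$W$ of a finite sum of copies of $\ell^2(\Gamma)$, then
\begin{equation}\label{ranknull}
\dim W=\dim\ker L+\dim\overline{LW}\,.
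\end{equation}

Let $E_\lambda=\ker(A-\lambda)$, so that $\dim E_\lambda=\mu(\{\lambda\})$. For
an invariant set $I$, let $E_\lambda(I)$ consist of the elements of $E_\lambda$
that vanish on $I$. Put
$$\rk_\lambda(I)=\dim E_\lambda-\dim E_\lambda(I)\,,\qquad
h(I)=\sum_{\lambda\neq0}\rk_\lambda(I)\,.$$
Here and below $\lambda$ runs over the atoms of $\mu$. They form a
deterministic countable subset of $[-D,D]$. Applying (\ref{ranknull}) to the
restriction to $I$ gives
\begin{equation}\label{upper}
\rk_\lambda(I)\leq\min\{\mu(\{\lambda\}),\,\bP(o\in I)\}\,.
\end{equation}

\begin{lemma}\label{lower}
If $\mu$ is purely atomic and $I$ is an invariant set of roots, then
$\bP(o\in I)\leq D\,h(I)$.
\end{lemma}
\proof
The space $W=\bigoplus_{\lambda\neq0}(E_\lambda\ominus E_\lambda(I))$ has
dimension $h(I)$. Let $\Pi$ be its projection. If $x\in I$, then the projection
of $\delta_x$ to $E_\lambda$ is orthogonal to $E_\lambda(I)$. Almost surely the
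$E_\lambda$ span $\ell^2(\Gamma)$, so $A\delta_x\in W$. This vector is nonzero
and supported on the $D$ neighbours of $x$ in $G$. Hence
$\sum_{y\sim o}\<\Pi\delta_y,\delta_y\>\geq1$ whenever $o\in I$. Now take
expectations. \qed

\subsection{Resampling a socket}
Let $\cG$ be a $\sigma$-algebra generated by the labels, the skeleton and some
auxiliary variables independent of $\omega$ and the labels. An invariant
$\cG$-measurable set of roots is called {\bf admissible}. Given an admissible
set $I$ and a vertex $x$, consider the events
\begin{align*}
X_\lambda(x)&=\{\psi(x)\neq0\mbox{ for some }\psi\in E_\lambda(I)\}\,,\\
Y_\lambda(x)&=\{(\lambda-A)\psi=\delta_x\mbox{ for some }
\psi\in\ell^2(\Gamma)\mbox{ vanishing on }I\}\,.
\end{align*}

\begin{lemma}\label{resample}
Let $I,J$ be admissible. Suppose that the roots in $J$ have order $s$, where
$\gamma^s\leq1/2$. Then for $0<|\lambda|\leq D$,
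$$\bP(o\in J,\,X_\lambda(o))\leq2\gamma^s\,\bP(o\in J,\,Y_\lambda(o))\,.$$
\end{lemma}
\proof
Suppose that $o\in J$ and let $B$ be the body of its socket. Sockets are
disjoint, so $B\cap I=\emptyset$. Condition on $\cG$ and on the switches of all
other sockets. This determines the adjacency operator $A_0$ of $\omega$
restricted to $\Gamma\setminus B$. Consider the problem
\begin{equation}\label{outside}
f\in\ell^2(\Gamma\setminus B),\quad f|_I=0,\quad f(o)=1,\quad
(\lambda-A_0)f=t\delta_o\,.
\end{equation}
It is solvable for at most one real $t$. Indeed, for two solutions,
$t=\<(\lambda-A_0)f,f'\>=\<f,(\lambda-A_0)f'\>=t'$.

If $X_\lambda(o)$ holds, normalize $\psi(o)=1$. Then $\psi(u_1)=v_\lambda$, and
the restriction of $\psi$ solves (\ref{outside}) with $t=v_\lambda$. So if
(\ref{outside}) has no solution, then $X_\lambda(o)$ is impossible.

Otherwise let $(f,t)$ be a solution. By Lemma \ref{anti} it remains to show
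that $v_\lambda\neq t$ implies $Y_\lambda(o)$. If $v_\lambda$ is finite, extend
$f$ to $B$ by the solution $\phi$ on the comb with $\phi(o)=1$. The resulting
function $\psi$ satisfies $(\lambda-A)\psi=(t-v_\lambda)\delta_o$. If
$v_\lambda=\infty$, take $\phi$ with $\phi(o)=0$ and $\phi(u_1)=-1$, and extend
it by zero. Then $(\lambda-A)\phi=\delta_o$. \qed

\subsection{Replacing a set by a nearby set}
The next lemma is deterministic. It will allow us to sum the right hand side of
Lemma \ref{resample} over $\lambda$.

\begin{lemma}\label{indep}
Let $I,J'$ be sets of vertices. Suppose that for each $x\in J'$ there is
$y\in I$ which is strictly closer in $\omega$ to $x$ than to any other point of
$J'$, and at finite distance from $x$. Then the spaces
$$Z_\lambda=\{\psi\in\ell^2(\Gamma)\,\mid\,\psi|_I=0,\
(\lambda-A)\psi\mbox{ is supported on }J'\}$$
are linearly independent.
\end{lemma}
\proof
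Suppose that a finite sum $\sum_i\psi_i$ vanishes, where
$0\neq\psi_i\in Z_{\lambda_i}$ and the $\lambda_i$ are distinct. The functions
$f_k=\sum_i\lambda_i^k\psi_i$ vanish on $I$, and the functions
$b_k=f_{k+1}-Af_k$ are supported on $J'$. We have $f_0=0$, but by the
Vandermonde determinant not all the $f_k$ are zero. Let $k$ be the least index
with $f_{k+1}\neq0$. Then $f_{k+1}=b_k$.

Choose $x\in J'$ with $b_k(x)\neq0$. Let $y$ be as in the hypothesis, at
distance $l$ from $x$. Then
$$f_{k+1+l}=A^lb_k+A^{l-1}b_{k+1}+\dots+b_{k+l}\,.$$
At $y$ all the terms but the first vanish. The first equals $b_k(x)$ times the
number of shortest open paths from $x$ to $y$. So $f_{k+1+l}(y)\neq0$, a
contradiction. \qed

\begin{proposition}\label{move}
Suppose that $\mu$ is purely atomic. Let $I,J$ be admissible, and let the roots
in $J$ have order $s$, where $\gamma^s\leq1/2$. Assume that for every $x\in J$,
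\begin{itemize}
\item $d(x,I)\leq R$,
\item at most $m$ points $x'\in J$ satisfy $d(x,x')\leq2R$.
\end{itemize}
Then $h(J)\leq\big(1+2(D+1)m\gamma^s\big)h(I)$.
\end{proposition}
\proof
Restriction to $J$ maps $E_\lambda(I)$ into
$\ell^2(\{x\in J\mid X_\lambda(x)\})$, and its kernel is $E_\lambda(I\cup J)$.
By (\ref{ranknull}) and Lemma \ref{resample}, for $\lambda\neq0$,
\begin{equation}\label{loss}
\rk_\lambda(J)\leq\rk_\lambda(I\cup J)\leq
\rk_\lambda(I)+2\gamma^s\,\bP(o\in J,\,Y_\lambda(o))\,.
\end{equation}
Attach new independent uniform variables to the vertices. Let $J'$ consist of
those $x\in J$ whose variable is the smallest among the points of $J$ within
distance $2R$ of $x$. Then
\begin{equation}\label{thin}
\bP(o\in J,\,Y_\lambda(o))\leq m\,\bP(o\in J',\,Y_\lambda(o))\,.
\end{equation}
Distinct points of $J'$ are more than $2R$ apart, so Lemma \ref{indep} applies.
The addition map from any finite direct sum of the $Z_\lambda$ to
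$\ell^2(\Gamma)$ is injective. Hence $\sum_\lambda\dim Z_\lambda\leq1$.

The operator $\lambda-A$ on $Z_\lambda$ has kernel $E_\lambda(I)$. Its image
contains $\delta_x$ for each $x\in J'$ satisfying $Y_\lambda(x)$. Therefore
$$\dim Z_\lambda\geq\mu(\{\lambda\})-\rk_\lambda(I)
+\bP(o\in J',\,Y_\lambda(o))\,.$$
Sum over all atoms and use $\sum_\lambda\mu(\{\lambda\})=1$. With (\ref{upper})
and Lemma \ref{lower} we get
$$\sum_\lambda\bP(o\in J',\,Y_\lambda(o))\leq h(I)+\rk_0(I)\leq(D+1)h(I)\,.$$
Together with (\ref{loss}) and (\ref{thin}) this proves the proposition. \qed

\section{Random walks on the infinite clusters}\label{walks}
\subsection{Growth and isoperimetry}
Let $\rho(n)$ be the least $r$ with $V(r)\geq n$. We have
$V(a+b)\leq V(a)V(b)$. Moreover, for integers $n\geq2$ and $k\geq1$,
\begin{equation}\label{growth}
c\log n\leq\rho(n)\leq C\sqrt n\,,\qquad\rho(kn)\leq3k\rho(n)\,.
\end{equation}
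For the last inequality, place $k$ disjoint balls of radius $\rho(n)$ along a
geodesic ray. Let $\Phi(n)$ be the least size of the edge boundary of a finite
set with at least $n$ vertices. By the inequality of Coulhon and Saloff-Coste
\cite{CS}, a finite nonempty set $F$ has at least $|F|/(2\rho(2|F|))$ boundary
edges. Thus (\ref{growth}) gives $\Phi(n)\geq n/(18\rho(n))$. Write $C(o)$ for
the cluster of $o$ in $\omega$.

\begin{statement}\label{sharp}{\rm \cite{DERST}}
Consider bond percolation with $p>p_c$ on an infinite, connected, locally
finite transitive graph. There is $c>0$ such that for all large $n$,
$$\bP(n\leq|C(o)|<\infty)\leq e^{-c\Phi(n)}\,.$$
\end{statement}

We use only the consequence
\begin{equation}\label{tail}
\bP(|C(o)|=n)\leq e^{-cn/\rho(n)}\qquad\mbox{for all large }n.
\end{equation}
This was known earlier for nonamenable groups \cite{HH} and for groups of
polynomial growth \cite{CMT}.

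In the rest of this section $j$ is a sufficiently large integer, and
$$r_j=\rho(2^j),\qquad a_j=r_jj^5,\qquad t_j=r_j^2j^{12}\,.$$
We say that $x\in K$ is {\bf $j$-trapped} if it lies in a set $F$ which is
connected in $\omega^*$, has at most $2^jj^3$ vertices, and has fewer than
$|F|/a_j$ boundary edges in $\omega^*$. The next lemma passes from cluster
tails to isoperimetry by a familiar argument (compare \cite{Pete}).

\begin{lemma}\label{trapped}
$\bP(o\mbox{ is $j$-trapped})\leq e^{-j^2}$.
\end{lemma}
\proof
Let $F\ni o$ be as in the definition. It has at least one boundary edge in
$\omega^*$, so $|F|>j^5$. Add to $F$ the teeth joined to it by open switches.
We obtain a set which is connected in $\omega$, of size
$n\in[j^5,2^{j+1}j^3]$, with fewer than $n/a_j$ open boundary edges. By
(\ref{growth}), $\rho(n)\leq6j^3r_j$, and also $\log n\leq j$. So the number of
these edges is at most $k=\lfloor6n/(j\rho(n)\log n)\rfloor$.

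For a fixed set $F'\ni o$ and a set $U$ of its boundary edges, the probability
that $F'$ is connected in $\omega$ with open boundary exactly $U$ is
$(p/(1-p))^{|U|}\,\bP(C(o)=F')$. Summing over $U$ and $F'$ and using
(\ref{tail}), the probability that a set as above of size $n$ exists is at most
$$\Big(1+\frac{Dn}{1-p}\Big)^k\,\bP(|C(o)|=n)\leq e^{-cn/\rho(n)}
\leq e^{-c\sqrt n}\,.$$
Now sum over $n\geq j^5$. \qed

\subsection{Return probabilities}
Let $\Delta$ be the Laplacian of $\omega^*$ and let $P=\mathrm{Id}-\Delta/(2D)$.
This is a symmetric Markov kernel, and $0\leq P\leq\mathrm{Id}$ as an operator.
Call $x\in K$ {\bf $j$-regular} if $P^{2t_j}(x,x)\leq2^{-j}j^{-2}$. If $x$ and
$y$ are $j$-regular and $t\geq t_j$, then
\begin{equation}\label{offdiag}
P^{2t}(x,y)\leq\|P^{t_j}\delta_x\|\,\|P^{t_j}\delta_y\|\leq2^{-j}j^{-2}\,.
\end{equation}

\begin{lemma}\label{regular}
$\bP(o\in K\mbox{ and $o$ is not $j$-regular})\leq8^{-j}$.
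\end{lemma}
\proof
We use the usual Faber--Krahn argument for a killed walk. Let $n=2^jj^3$, and
let $U$ be the set of vertices of $K$ that are not $j$-trapped. Considering
components, we see that each $F\subseteq U$ with $|F|\leq n$ has at least
$|F|/a_j$ boundary edges in $\omega^*$. Put
${\cal E}(f)=\<(\mathrm{Id}-P)f,f\>$. Cheeger's inequality gives
${\cal E}(f)\geq\|f\|^2/(2Da_j)^2$ for every $f\geq0$ supported on such a set.

Let $P_U=\chi_UP\chi_U$ and $u_t=P_U^t\chi_U\delta_o$. Since
$\|u_t\|_1\leq1$, the function $f=(u_t-1/n)_+$ is supported on at most $n$
vertices. It satisfies $\|f\|^2\geq\|u_t\|^2-2/n$ and
${\cal E}(f)\leq{\cal E}(u_t)$. Hence
$$\|u_{t+1}\|^2\leq\|u_t\|^2-{\cal E}(u_t)\leq
\|u_t\|^2-\frac{\|u_t\|^2-2/n}{(2Da_j)^2}\,.$$
Iterating, $\|u_{t_j}\|^2\leq2/n+e^{-j^2/(4D^2)}$.

Let $q$ be the probability, given $\omega^*$, that the walk from $o$ visits a
$j$-trapped vertex by time $2t_j$. For $o\in K$ we have
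$P^{2t_j}(o,o)\leq\|u_{t_j}\|^2+q$. So $o$ is $j$-regular if $q\leq4^{-j}$.
Since $P$ is symmetric, mass transport and Lemma \ref{trapped} give
$\bE q\leq(2t_j+1)e^{-j^2}$. As $t_j\leq C2^jj^{12}$, the lemma follows from
Markov's inequality. \qed

\subsection{Short steps and nearby sockets}
We set
$$R_j=\Big\lfloor\frac{r_j-1}{8}\Big\rfloor,\qquad
\tau_j=\Big\lfloor\frac{R_j^2}{8j}\Big\rfloor,\qquad
n_j=j^{14},\qquad m_j=j^{17},\qquad s_j=\lceil\log^2j\rceil\,.$$
By (\ref{growth}), $R_j\geq cj$ and $R_{j-1}\geq cr_j$. In particular
$\tau_j\geq cr_j^2/j$, and
\begin{equation}\label{scales}
V(8R_j)<2^j\,,\qquad n_j\tau_j\geq t_j\,.
\end{equation}

\begin{lemma}\label{short}
For every $x$, $\ \sum_{y:\,d(x,y)>R_j}P^{\tau_j}(x,y)\leq2^{-j}$.
\end{lemma}
\proof
The Carne--Varopoulos bound \cite[Chapter 13]{LP} states that
$P^t(x,y)\leq2e^{-d(x,y)^2/(2t)}$. For $k>R_j$ we have
$V(k)\leq V(R_j)^{2k/R_j}\leq e^{2jk/R_j}$ and $k^2/(2\tau_j)\geq4jk/R_j$. So
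the sum is at most
$$2\sum_{k>R_j}e^{-2jk/R_j}\leq\frac{R_j}{j}\,e^{-2j}\leq2^{-j}\,.\qed$$

\begin{lemma}\label{near}
The probability that $o\in K$ and no root $x$ of order $s_j$ satisfies
$d(o,x)\leq R_{j-1}$ is at most $j^{-17}$.
\end{lemma}
\proof
Let $i=\lfloor j^{1/8}\rfloor$, and suppose that $o\in K$ is not $i$-trapped.
As long as a $d$-ball around $o$ has at most $2^i$ vertices, increasing its
radius by one multiplies its size by at least $1+1/(Da_i)$. So the ball of
radius $Da_ii=Dr_ii^6$ has at least $2^i$ vertices.

Let $k=\lfloor j/i\rfloor$. Then $V(\lceil r_j/k\rceil)^k\geq2^j\geq2^{ik}$,
so $r_i\leq\lceil r_j/k\rceil\leq Cir_j/j$. Hence
$Dr_ii^6\leq Cj^{-1/8}r_j\leq R_{j-1}$. By Lemmas \ref{trapped} and
\ref{abundant}, the probability in question is at most
$e^{-i^2}+e^{Cs_j^2}2^{-i}\leq j^{-17}$. \qed

\section{The density of states of supercritical percolation}\label{final}
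\subsection{A stationary branching random walk}
Fix a large $j_0$, and let $N>j_0$. Given the labels and the skeleton, we
construct a random forest of {\bf particles}, each with a position in $K$. We
use auxiliary variables independent of everything else, and we include them in
$\cG$.

Generation $0$ has {\bf level} $N$. It has a particle at each vertex of $K$
independently with probability $2^{-N}$. It is followed by $n_{N-1}$
generations of level $N-1$, then by $n_{N-2}$ generations of level $N-2$, and
so on. We end with $n_{j_0}$ generations of level $j_0$, and we denote the last
generation by $g^*$. Before generation $g^*$, a particle in the last generation
of a level has two children and every other particle has one. A child of level
$j$ is placed by an independent walk with kernel $P^{\tau_j}$ from the position
of its parent.

The kernel $P$ is doubly stochastic on $K$. So, given $\omega^*$, a generation
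of level $j$ has on average $2^{-j}$ particles at each vertex of $K$.

\begin{definition}
A particle $\nu$ of level $j$ at position $x$ is {\bf good} if
\begin{itemize}
\item[(a)] there is a root of order $s_j$ within $d$-distance $R_{j-1}$ of $x$,
\item[(b)] its parent is within $d$-distance $R_j$ of $x$,
\item[(c)] at most $m_j$ particles of its generation are within $d$-distance
$8R_j$ of $x$.
\end{itemize}
In generation $0$ we require only (a). For a good particle, $\sigma(\nu)$ is
the root $z$ as in (a) for which $x^{-1}z$ comes first in a fixed enumeration
of $\Gamma$.
\end{definition}

\begin{lemma}\label{bad}
In any generation of level $j$, the expected number of particles at $o$ that
are not good is at most $5\cdot2^{-j}j^{-17}$.
\end{lemma}
\proof
By Lemma \ref{near}, the failure of (a) contributes at most $2^{-j}j^{-17}$. By
Lemma \ref{short} and the symmetry of $P$, the failure of (b) contributes at
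most $4^{-j}$.

For (c), let $F$ be the event that every vertex of $K$ within $d_G$-distance
$8R_j$ of $o$ is $i$-regular for all $i>j$. By Lemma \ref{regular} and
(\ref{scales}), $F$ fails with probability at most
$2^j\sum_{i>j}8^{-i}\leq4^{-j}$. Fix a skeleton for which $F$ holds and
$o\in K$. We estimate the expected number of ordered pairs of distinct
particles $(\nu,\nu')$ in the given generation such that $\nu$ is at $o$ and
$\nu'$ is within distance $8R_j$ of $o$. There are three kinds of pairs.
\begin{itemize}
\item Pairs with different ancestors in generation $0$ contribute at most
$4^{-j}V(8R_j)\leq2^{-j}$.
\item For each $\nu$, exactly one $\nu'$ has a line of descent that separates
from that of $\nu$ at the start of level $j$. These pairs contribute at most
$2^{-j}$.
\item Suppose that the lines separate at the start of level $i>j$. Since then
each has made the same number $t\geq n_i\tau_i\geq t_i$ of steps. The expected
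number of such pairs with $\nu'$ at $y$ is
$$\sum_{z\in K}2^{-i-1}\cdot2\cdot4^{i-j}P^t(z,o)P^t(z,y)
=2^{i-2j}P^{2t}(o,y)\leq4^{-j}i^{-2}\,,$$
by (\ref{offdiag}). Summing over $y$ and $i$ gives at most $2^{-j}$.
\end{itemize}
A particle violating (c) is the first member of at least $m_j$ pairs. So the
failure of (c) contributes at most $2^{-j}(3/m_j+4^{-j})$. \qed

\vskip0.1in
Let $J_g$ be the set of roots $\sigma(\nu)$, where $\nu$ runs over the
particles of generation $g$ that are good and have only good ancestors.

\begin{proposition}\label{tower}
If $j_0$ is large enough, then for every $N>j_0$ the sets $J_g$ are admissible
and have the following properties.
\begin{enumerate}
\item $\bP(o\in J_0)\leq2^{-N}$.
\item $\bP(o\in J_{g^*})\geq\theta\,2^{-j_0-1}/m_{j_0}$.
\item Let generation $g\geq1$ have level $j$, and let $x\in J_g$. Then
$d(x,J_{g-1})\leq3R_j$, and at most $m_j$ points of $J_g$ are within distance
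$6R_j$ of $x$.
\end{enumerate}
\end{proposition}
\proof
The construction is equivariant and does not look at the switches of the
sockets, so the sets are admissible. The first property follows by mass
transport from $\nu$ to $\sigma(\nu)$.

A particle of level $j$ has exactly $2^{j-j_0}$ descendants in generation
$g^*$. Consider the particles of generation $g^*$ at $o$ which are not good or
have an ancestor that is not good. By Lemma \ref{bad} and mass transport, their
expected number is at most
$$2^{-j_0}\sum_{j\geq j_0}5n_jj^{-17}\leq2^{-j_0}\theta/2\,.$$
The expected number of all particles of this generation at $o$ is
$2^{-j_0}\theta$. By (c), a given root equals $\sigma(\nu)$ for at most
$m_{j_0}$ good particles of the generation. Another mass transport gives the
second property.

Finally, let $x=\sigma(\nu)$ and let $\nu^+$ be the parent of $\nu$. Its level
is $j$ or $j+1$. We have $\sigma(\nu^+)\in J_{g-1}$, and
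$d(x,\sigma(\nu^+))\leq3R_j$ by (a) and (b). If $\sigma(\nu')\in J_g$ is within
distance $6R_j$ of $x$, then $\nu'$ is within distance $8R_j$ of $\nu$. So (c)
gives the third property. \qed

\subsection{The main result}
\begin{theorem}\label{main}
Let $G$ be a Cayley graph of an infinite finitely generated group, and consider
Bernoulli bond percolation on $G$. If $p_c<p<1$, then the density of states
$\mu_p$ has a nonzero continuous part. If $p<p_c$, then $\mu_p$ is purely
atomic.
\end{theorem}
\proof
For $p<p_c$ all clusters are finite. Let $p_c<p<1$, and suppose that $\mu_p$ is
purely atomic. Fix $j_0$ as in Proposition \ref{tower}, so large that also
$\gamma^{s_{j_0}}\leq1/2$. Apply Proposition \ref{move} with $J=J_g$,
$I=J_{g-1}$ and $R=3R_j$ for $g=1,\dots,g^*$. We obtain
$$h(J_{g^*})\leq h(J_0)\prod_{j\geq j_0}
\big(1+2(D+1)m_j\gamma^{s_j}\big)^{n_j}\,.$$
The product does not depend on $N$. It is finite, because $n_jm_j=j^{31}$ while
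$\gamma^{s_j}$ decays faster than any power of $j$. By Lemma \ref{lower} and
Proposition \ref{tower}, the left hand side is at least
$\theta\,2^{-j_0-1}/(Dm_{j_0})$. So $h(J_0)$ is bounded below by a positive
number independent of $N$. On the other hand, by (\ref{upper}),
$$h(J_0)\leq\sum_\lambda\min\{\mu_p(\{\lambda\}),2^{-N}\}\,,$$
and this tends to zero as $N\to\infty$ by dominated convergence. This
contradiction proves the theorem. \qed

\vskip0.1in
The range of $p$ cannot be enlarged to include $p=1$.

\begin{corollary}
On the Cayley graph of Statement \ref{sGZ} we have $0<p_c<1$, and $\mu_p$ has a
continuous part if and only if $p_c<p<1$. In particular, the total mass of the
atoms is not monotone in $p$.
\end{corollary}
\proof
The group has exponential growth. Hence $p_c<1$ \cite{LP}, and all clusters are
finite at $p_c$ \cite{Hut}. Now apply Statement \ref{sGZ} and
Theorem \ref{main}. \qed

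\vskip0.1in
We return to lamplighter groups. Let $q\geq2$, let $E$ be the edge set of $G$,
and put $\Lambda=(\bigoplus_E\bZ/q)\rtimes\Gamma$. For $s\in S$, let
$e_s\in\bR\Lambda$ be the average of the $q$ elements of the lamp group at the
edge $\{o,s\}$. The self-adjoint element $L=\sum_{s\in S}e_ss$ is $D$ times the
law of a random walk on $\Lambda$. In each step the lamplighter crosses an edge
and randomizes its lamp.

\begin{corollary}
For every $\Gamma$ and $S$, the operator $L$ on $\ell^2(\Lambda)$ has a nonzero
continuous spectral subspace if $1/q>p_c$. It has pure point spectrum if
$1/q<p_c$.
\end{corollary}
\proof
We use the identity of \cite{LNW}, to which the second assertion is also due.
The von Neumann trace of $L^k$ is the sum of $q^{-b}$ over the closed walks of
length $k$ at $o$ in $G$, where $b$ is the number of distinct edges used. This
is the $k$-th moment of $\mu_{1/q}$. So $\mu_{1/q}$ is the spectral measure of
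$L$. The trace is faithful, hence $L$ has pure point spectrum exactly when this
measure is purely atomic. \qed

\vskip0.1in\noindent
{\bf Remark:} At $p=p_c$ the measure $\mu_p$ is purely atomic whenever the
critical clusters are finite. A proof of their finiteness for all
quasi-transitive graphs with $p_c<1$ has been announced in \cite{OAI}. With
that result, Theorem \ref{main} takes the following form: on every Cayley graph
and for every $p<1$, the density of states has a continuous part if and only if
there is an infinite cluster. Our argument does not decide whether the
continuous part is absolutely continuous, and it does not cover site
percolation.

\begin{thebibliography}{99}
\bibitem{AL} D. Aldous and R. Lyons, {\it Processes on unimodular random
networks}, Electron. J. Probab. {\bf 12} (2007), 1454--1508.
\bibitem{BO} S. Becker and I. Oltman, {\it Quantum percolation conjecture on
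regular trees}, arXiv:2609.38017.
\bibitem{BSV} C. Bordenave, A. Sen and B. Vir\'ag, {\it Mean quantum
percolation}, J. Eur. Math. Soc. {\bf 19} (2017), 3679--3707.
\bibitem{CCFST} J. T. Chayes, L. Chayes, J. R. Franz, J. P. Sethna and S. A.
Trugman, {\it On the density of states for the quantum percolation problem},
J. Phys. A {\bf 19} (1986), L1173--L1177.
\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion, {\it Supercritical
percolation on graphs of polynomial growth}, Duke Math. J. {\bf 173} (2024).
\bibitem{CS} T. Coulhon and L. Saloff-Coste, {\it Isop\'erim\'etrie pour les
groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana {\bf 9} (1993),
293--314.
\bibitem{DERST} S. Diskin, P. Easo, R. Ramanan Radhakrishnan, B. Sudakov and
V. Tassion, {\it Supercritical sharpness of percolation}, arXiv preprint, 2026.
\bibitem{Elek} G. Elek, {\it $L^2$-spectral invariants and convergent sequences
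of finite graphs}, J. Funct. Anal. {\bf 254} (2008), 2667--2689.
\bibitem{GZ} R. I. Grigorchuk and A. \.Zuk, {\it The lamplighter group as a
group generated by a 2-state automaton, and its spectrum}, Geom. Dedicata
{\bf 87} (2001), 209--244.
\bibitem{HH} J. Hermon and T. Hutchcroft, {\it Supercritical percolation on
nonamenable graphs: isoperimetry, analyticity, and exponential decay of the
cluster size distribution}, Invent. Math. {\bf 224} (2021), 445--486.
\bibitem{Hut} T. Hutchcroft, {\it Critical percolation on any quasi-transitive
graph of exponential growth has no infinite clusters}, C. R. Math. Acad. Sci.
Paris {\bf 354} (2016), 944--947.
\bibitem{KS} I.-J. Kim and B. L. Shader, {\it Smith normal form and acyclic
matrices}, J. Algebraic Combin. {\bf 29} (2009), 63--80.
\bibitem{LNW} F. Lehner, M. Neuhauser and W. Woess, {\it On the spectrum of
lamplighter groups and percolation clusters}, Math. Ann. {\bf 342} (2008),
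69--89.
\bibitem{Lueck} W. L\"uck, {\it $L^2$-invariants: theory and applications to
geometry and $K$-theory}, Springer, 2002.
\bibitem{LP} R. Lyons and Y. Peres, {\it Probability on trees and networks},
Cambridge University Press, 2016.
\bibitem{Mann} A. Mann, {\it How groups grow}, Cambridge University Press,
2012.
\bibitem{OAI} OpenAI, {\it No percolation at criticality on quasi-transitive
graphs}, preprint, github.com/openai/math, 2026.
\bibitem{Pete} G. Pete, {\it A note on percolation on $\bZ^d$: isoperimetric
profile via exponential cluster repulsion}, Electron. Commun. Probab. {\bf 13}
(2008), 377--392.
\bibitem{SVW} C. Shubin, R. Vakilian and T. Wolff, {\it Some harmonic analysis
questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal. {\bf 8}
(1998), 932--964.
\bibitem{Ves} I. Veseli\'c, {\it Spectral analysis of percolation
Hamiltonians}, Math. Ann. {\bf 331} (2005), 841--865.
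\end{thebibliography}
\end{document}
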